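\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\def\d{\,{\rm d}}
\def\na{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\bS{\overline{\Sigma}}

\begin{document}

\begin{center}
{\LARGE Diffusion limit for Lennard-Jones type particles\\[8pt]
in three dimensions, at all densities and temperatures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm

\noindent{\bf Abstract.} We derive the nonlinear diffusion equation $\partial_t\rho=\Delta P(\rho)$, where $P$ is the thermodynamic pressure, from a three-dimensional system of Langevin particles interacting through a finite range potential of Lennard-Jones type. The result holds for all densities and temperatures, whether or not phase transitions occur, and for all initial laws whose entropy is of the order of the volume. It also holds for interacting Brownian particles. The main step is the uniform integrability of the microscopic stress. Modified test functions show that strongly compressed particles are mechanically stable. This forces large stresses to be uniformly elliptic, and elliptic regularity then gives a gain of integrability.

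\tableofcontents

\section{Introduction}

\subsection{The interacting Langevin system}

We study the diffusive scaling limit of $N$ particles on the torus $\Lambda=(\R/L\Z)^3$, with $N$ of order $L^3$, whose positions and velocities solve
\begin{equation}\label{eq:lang}
\d q_i=p_i\d t,\qquad \d p_i=F_i\d t-p_i\d t+\sqrt2\d B_i .
\end{equation}
Here the $B_i$ are independent Brownian motions, $F_i=-\na_{q_i}U$ and $U(q)=\sum_{i<j}V(q_i-q_j)$. This is a basic model of a colloidal suspension. We also consider its overdamped version
\begin{equation}\label{eq:over}
\d q_i=F_i\d t+\sqrt2\d B_i .
\end{equation}
Mass, friction and temperature have been set to one by a choice of units. This only rescales $V$, and our assumptions are invariant under such rescalings.

Put $\eps=1/L$ and $x_i=\eps q_i$, and speed up time by $\eps^{-2}$. The law of \eqref{eq:lang} then solves the kinetic Fokker-Planck equation
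\[
\eps\,\partial_tf+\sum_ip_i\cdot\na_{x_i}f+\frac1\eps\sum_iF_i\cdot\na_{p_i}f=\frac1\eps\sum_i\na_{p_i}\cdot(p_if+\na_{p_i}f).
\]
The force is as strong as the collision operator, and there is no mean-field structure. One expects the empirical density
\[
\rho_\eps(t)=\eps^3\sum_i\delta_{\eps q_i(t/\eps^2)}
\]
to converge to the solution of
\begin{equation}\label{eq:macro}
\partial_t\rho=\Delta P(\rho)\quad\text{in }(0,T)\times\T^3,\qquad \rho(0)=\rho^{in},
\end{equation}
where $P$ is the equilibrium pressure. See \cite{Spohn} for background.

In dimension one, for repulsive potentials, this was proved by Varadhan \cite{Var} for \eqref{eq:over} and by Olla and Varadhan \cite{OV} for \eqref{eq:lang}, using the entropy method of \cite{GPV}. For a lattice model, Rezakhanlou \cite{Rez} showed that this method tolerates phase transitions. For particles in higher dimensions the closest results are the following two. Tremoulet \cite{Tre} treated \eqref{eq:lang} by the relative entropy method, which requires initial laws close to local equilibrium and a smooth solution of \eqref{eq:macro} that stays away from phase transitions. Uchiyama \cite{Uch} studied local equilibrium and the virial theorem for \eqref{eq:over}, and obtained the limit conditionally on an unproved moment bound for the local density. To our knowledge, the unconditional limit at general densities has remained open in dimension three.

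The obstruction is that the microscopic stress has the same size as the energy. Entropy bounds control it only in $L^1$, so a vanishing fraction of the particles, arranged for instance in compressed chains, might carry a finite part of it. We prove that this does not happen.

\subsection{Preliminaries on the potential and the pressure}

We assume that $V(z)=v(|z|)$, where $v\in C^\infty(0,\infty)$ vanishes on $[R_0,\infty)$, and that for some $s>6$, $c_0>0$ and $0<r_*<1\le R_0$,
\begin{equation}\label{hyp:V}
|v^{(k)}(r)|\le Cr^{-s-k}\quad(0\le k\le3),\qquad -v'(r)\ge c_0r^{-s-1}\quad(r\le r_*).
\end{equation}
No sign is imposed for $r>r_*$. The main example is the Lennard-Jones potential $Ar^{-12}-Br^{-6}$, with $A>0$ and $B$ arbitrary, smoothly cut off at any distance.

Such potentials are superstable. For a bounded set $D\subset\R^3$ let $Z(D,k)=\frac1{k!}\int_{D^k}\exp(-U)\d q$. We use two classical facts.
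\begin{itemize}
\item There is a continuous convex function $\cF$ on $[0,\infty)$, with $\cF(0)=0$, such that for every parallelepiped $D$,
\begin{equation}\label{eq:thermo}
|bD|^{-1}\log Z(bD,k)\to-\cF(\rho)\quad\text{as } b\to\infty,\ k/|bD|\to\rho .
\end{equation}
See \cite[Section 3.4]{Ru1}.
\item The function $\cF$ is $C^1$ on $(0,\infty)$; that is, the pressure is a continuous function of the density \cite{DM,Ru2}.
\end{itemize}
Thus $P(\rho)=\rho\cF'(\rho)-\cF(\rho)$, with $P(0)=0$, is continuous and nondecreasing on $[0,\infty)$. It is constant on intervals of phase coexistence. We neither assume nor exclude the existence of such intervals.

We denote by $G$ the invariant Gibbs probability measure. It is proportional to $\exp(-U-|p|^2/2)\d q\d p$ for \eqref{eq:lang} and to $\exp(-U)\d q$ for \eqref{eq:over}.

\subsection{Main results}

\begin{definition}\label{def:weak}
A weak solution of \eqref{eq:macro} is a nonnegative function $\rho\in L^\infty(0,T;L^{1+s/3}(\T^3))$ such that $P(\rho)\in L^{1+3/s}((0,T)\times\T^3)$ and, for all $\varphi\in C^\infty(\T^3)$ and $t\in[0,T]$,
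\begin{equation}\label{eq:weak}
\int\rho(t)\varphi\d x=\int\varphi\d\rho^{in}+\int_0^t\!\!\int P(\rho)\Delta\varphi\d x\d t' .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Assume \eqref{hyp:V}. Let the particles follow \eqref{eq:lang} or \eqref{eq:over}, with an initial law $h_0G$ such that
\begin{equation}\label{hyp:ent}
\int h_0\log h_0\d G\le CL^3 .
\end{equation}
Suppose that $\rho_\eps(0)$ converges weakly, in probability, to a deterministic finite measure $\rho^{in}\ne0$. Then, for every $T>0$, equation \eqref{eq:macro} has a unique weak solution $\rho$, and for every $\varphi\in C(\T^3)$,
\[
\sup_{t\le T}\Big|\int\varphi\d\rho_\eps(t)-\int\varphi\,\rho(t)\d x\Big|\longrightarrow0\quad\text{in probability as }\eps\to0 .
\]
\end{theorem}

\begin{remark}
The proof is specific to dimension three. Proposition \ref{prop:darcy} loses a logarithm in dimension two, and the exponents in Lemma \ref{lem:close} do not close in dimension four. Hard cores and potentials of infinite range are not covered.
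\end{remark}

Part of our argument resembles the treatment of the one-particle equation with a given force by Aceves-S\'anchez and Cesbron \cite{AC}, which builds on \cite{CMT}. There the solution is compared with a velocity translate of the equilibrium, and the equation is tested against $\varphi(x+\eps p)$, for which transport and friction cancel. Only the dissipation in velocity is then needed.

In Section \ref{sec:exist} we use analogous devices for $N$ particles. The velocities are written as a small random translate of a Maxwellian vector. Since our forces are singular, we keep only the part of $\Phi(q+p)$ that is affine in $p$, namely $\Phi(q)+p\cdot\na\Phi(q)$. For macroscopic observables this corrector is classical, cf.\ \cite{OV}. We use it also far below the interaction range, with $\na\Phi$ replaced by vector fields adapted to the configuration.

Section \ref{sec:apriori} contains the new estimate. A particle squeezed only along a line or within a plane sits at a saddle of its energy. That compression destabilizes transverse motion is familiar in the physics of amorphous solids \cite{Alex}. We prove that such particles are rare, so that the stress is uniformly elliptic up to a controlled error. Uniformly elliptic matrix fields with controlled double divergence have improved integrability, a phenomenon that goes back to \cite{FS}; see also \cite{Serre,GRS}. In Section \ref{sec:loc} we identify the local average of the stress with the pressure, along classical lines \cite{Var,OV,Uch}. Section \ref{sec:proof} concludes the proof, first for \eqref{eq:lang} and then for \eqref{eq:over}.

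\section{Existence of solution and entropy bounds}\label{sec:exist}

Until Section \ref{sec:overdamped} we consider \eqref{eq:lang}, in microscopic variables. Constants do not depend on $L$, which is large. Let $q_{ij}$ be a shortest representative of $q_i-q_j$, and put $r_{ij}=|q_{ij}|$ and $\hat q_{ij}=q_{ij}/r_{ij}$. We define
\[
r_i=1\wedge\min_{j\ne i}r_{ij},\qquad
\ell_i=\Big(1+\sum_{j\ne i}r_{ij}^{-s-2}\Big)^{-1/(s+2)}\le r_i,\qquad
\cE=\sum_i\ell_i^{-s}.
\]

\begin{lemma}\label{lem:pack}
\begin{itemize}
\item[\emph{(i)}] If $(\lambda_i)$ is either $(r_i)$ or $(\ell_i)$, then for every $i$,
\[
\sum_{j\ne i,\ \lambda_j\ge\lambda_i}r_{ij}^{-s}\le C\lambda_i^{-s},\qquad
\sum_{j:\ \lambda_j\ge\lambda_i}(1+r_{ij})^{-4}\le C\lambda_i^{-3}.
\]
\item[\emph{(ii)}] $\sum_{i\ne j}r_{ij}^{-s}\le C\cE$ and $c\,\cE-CN\le U\le C\cE$.
\item[\emph{(iii)}] If $\cE=O(L^3)$, then for every particle $a$ and every $\varrho\le L$,
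\[
\#\{j\ne a:r_{ja}\le\varrho\}\le CL\varrho^2,\qquad
\sum_{j\ne a}r_{ja}^{-2}\le CL,\qquad
\sum_{j\ne k,\ r_{jk}\le R_0}\frac1{1+r_{ja}}\le CL^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The points with $\lambda_j\ge\lambda_i$ are $\lambda_i$-separated, which gives (i). We shall always use (i) by charging a pair to its member with the smaller $\lambda$. In this way $\sum_{i\ne j}r_{ij}^{-s}\le C\sum_ir_i^{-s}$. Since
\begin{equation}\label{eq:subadd}
r_i^{-s}\le\ell_i^{-s}\le1+\sum_{j\ne i}r_{ij}^{-s},
\end{equation}
$\cE$ is comparable to $\sum_ir_i^{-s}$. Moreover $v(r)\ge cr^{-s}-C$ for $r\le R_0$, so $U\ge c\sum_ir_i^{-s}-C\sum_ir_i^{-3}$. This proves (ii).

Let $I$ be the set of particles within distance $\varrho$ of $q_a$, and suppose $|I|\ge2$. The balls $B(q_i,\ell_i/2)$, $i\in I$, are disjoint and have radius at most $\varrho$. Hence $\sum_I\ell_i^3\le C\varrho^3$, and H\"older's inequality gives
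\[
|I|\le CL^3(\varrho/L)^{3s/(s+3)},\qquad \sum_{i\in I}\ell_i^{-3}\le CL^3(\varrho/L)^{3(s-3)/(s+3)} .
\]
By (i), the second sum bounds the number of interacting pairs in $I$. Since $s>6$, the two exponents exceed $2$ and $1$ respectively. Summing over dyadic $\varrho$ gives (iii).
\end{proof}

The energy $H=U+|p|^2/2$ blows up at collisions and satisfies
\begin{equation}\label{eq:energy}
\d H=(3N-|p|^2)\d t+\sqrt2\,p\cdot\d B .
\end{equation}
Therefore \eqref{eq:lang} has a unique global solution, which never meets a collision. We write its law as $h_tG$.

It is enough to prove Theorem \ref{thm:main} under the assumption
\begin{equation}\label{hyp:bdd}
h_0\le\exp(C_1L^3).
\end{equation}
Indeed, under \eqref{hyp:ent} the event $\{h_0>\exp(ML^3)\}$ has initial probability at most $C/M$. Conditioning on its complement gives \eqref{hyp:bdd} and does not change $\rho^{in}$, and we may let $M\to\infty$ at the end. From now on we assume \eqref{hyp:bdd}, and we write
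\[
\la Y\ra=\frac1{TL^2}\int_0^{TL^2}\EE\,Y(t)\d t .
\]

\begin{prop}\label{prop:ent}
For every $t\ge0$ we have $\EE\exp(c(\cE+|p|^2))\le\exp(CL^3)$. Moreover $p(t)=g(t)+w(t)$, where $g(t)$ is a standard Gaussian vector in $\R^{3N}$ independent of $q(t)$, and
\begin{equation}\label{eq:w}
\int_0^\infty\EE|w|^2\d t\le CL^3,\qquad\text{so that}\qquad\la|w|^2\ra\le CL .
\end{equation}
\end{prop}

\begin{proof}
Placing the particles near distinct sites of a lattice shows that $\int\exp(-U)\d q\ge L^{3N}\exp(-CL^3)$. By Lemma \ref{lem:pack}(ii), the exponential bound holds under $G$. It then holds at time $t$, because the invariance of $G$ propagates \eqref{hyp:bdd}.

The function $h$ is bounded, is smooth for $t>0$ by hypoellipticity, and solves the backward equation of the adjoint process. Along the stationary adjoint process it defines a bounded martingale. It\^o's formula for $h\log h$ gives the entropy inequality
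\[
\int_0^\infty\!\!\int\frac{|\na_ph_t|^2}{h_t}\d G\d t\le\int h_0\log h_0\d G\le C_1L^3 .
\]
Let $g$ be the image of $p$ under the Knothe map that sends the conditional law of $p(t)$ given $q(t)$ to the standard Gaussian. Talagrand's inequality \cite{Tal}, which holds for this map, bounds $\EE(|p-g|^2\,|\,q)$ by twice the conditional relative entropy. The Gaussian logarithmic Sobolev inequality bounds this by the conditional relative Fisher information. Thus $\EE|p-g|^2\le\int|\na_ph_t|^2/h_t\d G$.
\end{proof}

Call an event \emph{negligible} if its probability is $O(L^{-k})$ for every $k$, uniformly in time. For a suitable $C_2$, outside a negligible event,
\begin{equation}\label{eq:good}
\cE+|p|^2\le C_2L^3,\qquad\max_i|g_i|\le\log L .
\end{equation}
The integrands below are bounded by polynomials in $L,\cE,|p|,|g|$. By the Cauchy-Schwarz inequality, negligible events contribute $O(L^{-k})$ to their expectations. We discard such events without further comment.

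\begin{prop}\label{prop:test}
Let $\xi=(\xi_i(q))_{i\le N}$ be locally Lipschitz away from collisions, with $\xi$ and $D\xi$ bounded by a fixed polynomial in $L$ and $\cE$. Suppose that $\max_i|\xi_i|\le\Xi$ and $\|D\xi\|_{\rm op}\le\Theta$ whenever $\cE\le C_2L^3$. Then
\begin{align}
|\la F\cdot\xi+p\cdot D\xi\,p\ra|&\le C(L^2\Xi+1),\label{eq:test1}\\
|\la F\cdot\xi+\dv\xi\ra|&\le C\big(L^{1/2}\la|\xi|^2+|D\xi|^2\ra^{1/2}+L(\Xi+\Theta)+1\big),\label{eq:test2}
\end{align}
where $|D\xi|$ is the Hilbert-Schmidt norm.
\end{prop}

\begin{proof}
The path $q$ is $C^1$ and the law of $q(t)$ has a density. Hence $\frac{\rm d}{{\rm d}t}\xi(q)=D\xi\,p$ almost everywhere. It\^o's formula for $p\cdot\xi(q)$ and the identity $\EE\,g\cdot\xi=0$ give
\[
\la F\cdot\xi+p\cdot D\xi\,p\ra=\la w\cdot\xi\ra+\frac1{TL^2}\Big[\EE\,p\cdot\xi\Big]_0^{TL^2}.
\]
The right-hand side is at most $C(L^{1/2}\la|\xi|^2\ra^{1/2}+L\Xi+1)$ in absolute value, which implies \eqref{eq:test1}. Now insert $p=g+w$. We have $\la g\cdot D\xi\,g\ra=\la\dv\xi\ra$. The two mixed terms are bounded by $\la|w|^2\ra^{1/2}\la|D\xi|^2\ra^{1/2}$ each, and $|w\cdot D\xi\,w|\le\Theta|w|^2$ on \eqref{eq:good}. This proves \eqref{eq:test2}.
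\end{proof}

\section{A priori estimates}\label{sec:apriori}

Let $\eta$ be the periodization of $c(1+|z|^2)^{-2}$, normalized to have integral one. It satisfies
\begin{equation}\label{eq:eta}
|\na\eta|+|D^2\eta|\le C\eta,\qquad\eta(y+z)\le C(1+|z|)^4\eta(y).
\end{equation}
Write $\eta_i=\eta(x-q_i)$ and $\eta_{ij}=\int_0^1\eta(x-q_j-\theta q_{ij})\d\theta$. The local density, momentum, energy and (Irving-Kirkwood) stress are
\begin{gather*}
n=\sum_i\eta_i,\qquad m=\sum_i\eta_ip_i,\qquad e=\sum_i\eta_i\ell_i^{-s},\\
\Sigma=\sum_i\eta_i\,p_i\otimes p_i-\sum_{i<j}\eta_{ij}\,r_{ij}v'(r_{ij})\,\hat q_{ij}\otimes\hat q_{ij}.
\end{gather*}
They satisfy the exact balance laws
\begin{equation}\label{eq:balance}
\partial_tn+\dv m=0,\qquad\d m+\dv\Sigma\d t=-m\d t+\sqrt2\sum_i\eta_i\d B_i .
\end{equation}
The balls $B(q_i,r_i/2)$ are disjoint. Together with H\"older's inequality, this gives
\begin{equation}\label{eq:holder}
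\sum_i\eta_ir_i^3\le C,\qquad n\le Ce^{3/(s+3)},\qquad\sum_i\eta_i\ell_i^{-3}\le Ce^{6/(s+3)} .
\end{equation}
For a random field $u(t,x)$ we put
\[
\|u\|_\beta=\Big\la L^{-3}\int_\Lambda|u|^\beta\d x\Big\ra^{1/\beta},\qquad\overline u(t,x)=\int_t^{t+1}u(t',x)\d t' .
\]
Convergence \emph{in measure} refers to the probability measure that defines these norms. Note that $\|e\|_1\le C$. Finally, $Q_b=(-b/2,b/2)^3$ and $\kappa_b=b^{-3}\mathbf 1_{Q_b}$.

\subsection{Unstable particles}

We call particle $i$ \emph{unstable} if the matrix $D_i=\sum_{j\ne i}D^2V(q_{ij})$ has an eigenvalue below $-\frac{c_0}2\ell_i^{-s-2}$, and \emph{stable} otherwise.

\begin{lemma}\label{lem:unst}
For every $\ell\in(0,1]$,
\[
\big\la\#\{i\text{ unstable}:\ \ell\le\ell_i\le2\ell\}\big\ra\le C(\ell^{2s}L^3+L).
\]
\end{lemma}

\begin{proof}
We have $|D_i|\le C\ell_i^{-s-2}$. Hence there are $c_1>0$ and a fixed finite set of unit vectors such that each particle to be counted satisfies $\ell^{s+2}\nu\cdot D_i\nu\le-2c_1$ for some $\nu$ in the set. Fix $\nu$. Let $\vartheta:\R^2\to[0,1]$ be smooth with bounded gradient, equal to $1$ on $[1,2]\times(-\infty,-2c_1]$ and supported in $[\frac12,4]\times(-\infty,-c_1]$. Define
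\[
\chi_i=\vartheta\big(\ell_i/\ell,\ \ell^{s+2}\nu\cdot D_i\nu\big),\qquad y_i=\ell^{1+s/2}F_i\cdot\nu,\qquad\xi_i=\ell^{1+s/2}\chi_i^4\tanh(y_i)\,\nu .
\]

Put $k_{ij}=(\ell/r_{ij})^{s+2}$ for $j\ne i$, and $k_{ii}=1$. Let $I=\{i:\ell/2\le\ell_i\le4\ell\}$. A particle of $I$ is at distance at least $\ell/2$ from every other particle. Therefore $\sum_{i\in I}k_{ij}\le C$ for every $j$. Also $\sum_jk_{ij}\le C$ for $i\in I$, by the definition of $\ell_i$. For $i\in I$, assumption \eqref{hyp:V} gives
\[
|\na_j\chi_i|\le C\ell^{-1}k_{ij},\qquad\ell^{1+s/2}|\na_jy_i|\le Ck_{ij},\qquad|\na_j\xi_i|\le C\chi_i^3k_{ij}.
\]
Schur's test yields $\|D\xi\|_{\rm op}\le C$. Moreover $|\xi_i|\le1$ and $|\xi|^2+|D\xi|^2\le C\sum_i\chi_i^4$.

Since $\nu\cdot\na_i(F_i\cdot\nu)=-\nu\cdot D_i\nu$, we find
\[
F_i\cdot\xi_i+\dv_i\xi_i\ge\chi_i^4\Big(y_i\tanh y_i+\frac{c_1}{\cosh^2y_i}\Big)-C\ell^{s/2}\chi_i^3\ge c\chi_i^4-C\ell^{2s},
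\]
by Young's inequality. By \eqref{eq:test2}, the quantity $Y=\la\sum_i\chi_i^4\ra$ satisfies $Y\le C(\ell^{2s}L^3+L^{1/2}Y^{1/2}+L)$. The claim follows.
\end{proof}

\subsection{Close pairs}

Lemma \ref{lem:unst} controls the energy of the unstable particles only when $\ell^{-s}\ll L^2$. Larger energies require another test field. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Given weights $\chi_a(q)\in[0,1]$ and a vector field $X$ on $\Lambda$ with $X(0)=0$, consider
\begin{equation}\label{eq:xi}
\xi_j=\sum_a\chi_aX(q_{ja}).
\end{equation}
With $\dot\chi_a=p\cdot\na_q\chi_a$ and $S_a=\sum_jp_j\cdot X(q_{ja})$, we have
\begin{align}
F\cdot\xi&=\sum_a\chi_a\sum_{j<k}\frac{-v'(r_{jk})}{r_{jk}}\ q_{jk}\cdot\big(X(q_{ja})-X(q_{ka})\big),\label{eq:force}\\
p\cdot D\xi\,p&=\sum_a\chi_a\sum_{j\ne a}p_j\cdot DX(q_{ja})(p_j-p_a)+\sum_a\dot\chi_aS_a .\label{eq:kin}
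\end{align}

\begin{lemma}\label{lem:close}
Let $\delta=1/(3s)$ and define $r_0$ by $r_0^{-s}=L^{2-\delta}$. There is $c_2>0$ such that
\[
\Big\la\sum_{\ell_i\le c_2r_0}\ell_i^{-s}\Big\ra\le CL^{3-\delta}.
\]
\end{lemma}

\begin{proof}
In \eqref{eq:xi} take $R=Lr_0^{1/2}$ and
\[
\chi_a=\chi(r_a/r_0),\qquad X(z)=\chi(|z|/R)\,\frac{r_0z}{\sqrt{r_0^2+|z|^2}} .
\]
The last factor is the gradient of a convex function. Thus
\[
|X|\le r_0,\qquad|DX(z)|\le\frac{Cr_0}{r_0+|z|},\qquad DX\ge-C\frac{r_0}{R}\,\mathrm{Id}=-C\frac{r_0^{1/2}}{L}\,\mathrm{Id},
\]
and $X(z)\cdot z\ge|z|^2/2$ for $|z|\le r_0$. We work on \eqref{eq:good}. The set $J=\{a:r_a\le2r_0\}$ has at most $(2r_0)^s\cE\le CL^{1+\delta}$ elements.

Fix $a\in J$ in \eqref{eq:force}. A pair with $r_{jk}\le r_*$ contributes at least $-Cr_0^{1/2}L^{-1}r_{jk}^{-s}$. If $r_a\le r_0$, the pair formed by $a$ and its nearest neighbour contributes at least $cr_a^{-s}$. A pair with $r_*<r_{jk}\le R_0$ contributes at least $-Cr_0/(1+r_{ja})$. By Lemma \ref{lem:pack}(ii) and (iii),
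\begin{equation}\label{eq:force2}
F\cdot\xi\ge c\sum_{r_a\le r_0}r_a^{-s}-CL^{3+\delta}r_0^{1/2}.
\end{equation}

We turn to \eqref{eq:kin}. Put $Y=\sum_{a\in J}|p_a|$. Then
\[
Y\le CL^{1+\delta}\log L+CL^{(1+\delta)/2}|w| .
\]
Lemma \ref{lem:pack}(iii) gives $\sum_{j\ne a}|p_j||DX(q_{ja})|\le C|p|\,r_0L^{1/2}\le Cr_0L^2$. Hence the first sum in \eqref{eq:kin} is at least
\[
-CL^{3+\delta}r_0^{1/2}-Cr_0L^2Y .
\]
The nearest neighbour of $a\in J$ is almost surely unique and belongs to $J$, and a particle is the nearest neighbour of a bounded number of others. Therefore $\sum_a|\dot\chi_a|\le CY/r_0$. By Lemma \ref{lem:pack}(iii) again, $\sum_j|X(q_{ja})|^2\le Cr_0^2LR^2=Cr_0^3L^3$. Given $q$, the sum $\sum_jg_j\cdot X(q_{ja})$ is a centred Gaussian with variance $\sum_j|X(q_{ja})|^2$. So, outside a negligible event,
\[
\max_a|S_a|\le Cr_0^{3/2}L^{3/2}(|w|+\log L).
\]
Using \eqref{eq:w}, we obtain $\la p\cdot D\xi\,p\ra\ge-CL^{3+\delta}r_0^{1/2}\log L$.

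Apply \eqref{eq:test1} with $\Xi=CL^{1+\delta}r_0$. Since $r_0^{1/2}=L^{-3\delta(1-\delta/2)}$, it follows from \eqref{eq:force2} that
\[
\Big\la\sum_{r_a\le r_0}r_a^{-s}\Big\ra\le CL^{3+\delta}r_0^{1/2}\log L\le CL^{3-\delta}.
\]

It remains to pass from $r_i$ to $\ell_i$. The particles with $r_j>r_0$ contribute at most $Cr_0^{-s}$ to the sum in \eqref{eq:subadd}. If $c_2$ is small and $\ell_i\le c_2r_0$, we therefore have $\ell_i^{-s}\le2\sum_{j\ne i,\,r_j\le r_0}r_{ij}^{-s}$. By Lemma \ref{lem:pack}(i), the sum of the right-hand side over $i$ is at most $C\sum_{r_a\le r_0}r_a^{-s}$.
\end{proof}

\begin{lemma}\label{lem:dilute}
For every $M\ge1$ we have $\big\la\sum_{a:\,n(q_a)\le M}r_a^{-s-1/2}\big\ra\le C_ML^3$.
\end{lemma}

\begin{proof}
In \eqref{eq:xi} take $\chi_a=\chi(n(q_a)/M)$ and $X(z)=\chi(|z|)|z|^{-1/2}z$. Then $X$ is bounded, $DX\ge-C\,\mathrm{Id}$ and $|DX(z)|\le C|z|^{-1/2}$. Let $J=\{a:n(q_a)\le2M\}$. At most $CM$ particles lie within distance $4$ of a given element of $J$. In particular a ball of radius $2$ contains at most $CM$ elements of $J$. Hence $|\xi_j|\le C_M$ and $\sum_{a\in J}\eta(q_{ja})\le C_M$ for every $j$.

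In \eqref{eq:force}, a given pair occurs for at most $CM$ values of $a$, and each time contributes at least $-Cr_{jk}^{-s}$. If $r_a\le r_*$, the pair formed by $a$ and its nearest neighbour contributes at least $c\chi_ar_a^{-s-1/2}$. Thus
\[
F\cdot\xi\ge c\sum_a\chi_ar_a^{-s-1/2}-C_M\cE .
\]
For $a\in J$, both $|\dot\chi_a|$ and $|S_a|$ are at most $C_M\sum_j\eta(q_{ja})|p_j|$. So \eqref{eq:kin} and the Cauchy-Schwarz inequality give
\[
|p\cdot D\xi\,p|\le C_M\sum_jr_j^{-1/2}|p_j|^2\le C_M\sum_jr_j^{-1/2}|g_j|^2+C_M\cE^{1/(2s)}|w|^2 .
\]
The average of the right-hand side is at most $C_ML^3$. We conclude by \eqref{eq:test1}.
\end{proof}

\subsection{Integrability of the stress}

We first deduce from the momentum balance that $\dv\dv\bS$ is controlled.

\begin{prop}\label{prop:darcy}
There are scalar random fields $\Pi$ and $\cN$ such that
\begin{equation}\label{eq:darcy}
\dv\dv\bS=\Delta(\Pi+\cN),\qquad\int_\Lambda\Pi\d x=\frac13\int_\Lambda\tr\bS\d x,\qquad\int_\Lambda\cN\d x=0 .
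\end{equation}
For $y\in\Lambda$ and $1\le b\le L$ they satisfy
\[
\|\Pi\|_{1+3/s}+\|\cN\|_2\le C,\qquad\|\Pi(\cdot+y)-\Pi\|_1\le\varpi(|y|/L),\qquad\|\cN*\kappa_b\|_2^2\le C/b,
\]
where $\varpi$ is nondecreasing, does not depend on $L$, and tends to $0$ at $0$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the Green function of $\Delta$ on $\Lambda$, so that $|\na\Gamma(x)|\le C|x|^{-2}$, and let $K=\na\Gamma*\eta$. By this bound and scaling, for $1\le\beta<3/2$,
\begin{gather*}
\|K\|_{L^2(\Lambda)}\le C,\qquad\|K*\kappa_b\|_{L^2(\Lambda)}^2\le C/b,\\
\|K\|_{L^\beta(\Lambda)}\le CL^{3/\beta-2},\qquad\|K(\cdot+y)-K\|_{L^1(\Lambda)}\le L\,\varpi_0(|y|/L).
\end{gather*}
Here $\varpi_0$ is the $L^1$ modulus of continuity of the gradient of the Green function of $\T^3$. Write $K[p]=\sum_iK(x-q_i)\cdot p_i$. By \eqref{eq:balance},
\[
\Delta^{-1}\dv\dv\bS=K[p](t)-K[p](t+1)-\overline{K[p]}(t)+\sqrt2\sum_i\int_t^{t+1}K(x-q_i)\cdot\d B_i .
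\]
Insert $p=g+w$. Let $\cN$ be the sum of the terms containing $g$ or $B$. Let $\Pi$ be the sum of the terms containing $w$, plus the spatial mean of $\frac13\tr\bS$.

The independence of $g(t)$ and $q(t)$, and It\^o's isometry, give $\|\cN\|_2^2\le CNL^{-3}\|K\|_{L^2}^2$. The same holds for $\cN*\kappa_b$ with $K*\kappa_b$ in place of $K$. The bounds on $\Pi$ follow from Minkowski's inequality, since $1+3/s<3/2$, $L^{-2}\sum_i|w_i|\le CL^{-1/2}|w|$, and \eqref{eq:w} holds. The spatial mean of $\tr\bS$ has bounded moments by Proposition \ref{prop:ent}.
\end{proof}

The next lemma is of the type proved in \cite{FS,GRS}. We include the short duality argument.

\begin{lemma}\label{lem:ell}
Let $1<\beta<3/2$. Let $A_1,A_2$ be integrable symmetric matrix fields on $\T^3$ with $\dv\dv(A_1+A_2)=0$. Suppose that $c'E\,\mathrm{Id}\le A_1\le C'E\,\mathrm{Id}$ for a function $E\ge0$ and constants $0<c'\le C'$. Then
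\[
\|E\|_{L^\beta}\le C(\|E\|_{L^1}+\|A_2\|_{L^\beta}),\qquad C=C(\beta,c',C').
\]
\end{lemma}

\begin{proof}
Extend the fields periodically, and let $\beta'>3$ be the conjugate exponent. The Pucci operator $\mathcal P(S)=\min\{a:S\ |\ c'\mathrm{Id}\le a\le C'\mathrm{Id}\}$ is concave and uniformly elliptic. For $0\le\psi\in C_c^\infty(Q_1)$, the problem $\mathcal P(D^2u)=\psi$ in $B_4$, $u=0$ on $\partial B_4$, has a solution $u\in C^2(B_4)\cap C(\overline{B_4})$ with
\[
\|u\|_{C^1(B_3)}+\|D^2u\|_{L^{\beta'}(B_3)}\le C\|\psi\|_{L^{\beta'}} .
\]
This follows from the Evans-Krylov theory, the Alexandrov-Bakelman-Pucci estimate and Caffarelli's interior $W^{2,\beta'}$ estimate \cite[Chapters 3 and 6--9]{CC}, with Sobolev embedding. Take $0\le\zeta\in C_c^\infty(B_3)$ equal to $1$ on $Q_1$. Then
\[
\int E\psi\le\int\zeta A_1:D^2u\le\int A_1:D^2(\zeta u)+C\|E\|_{L^1}\|u\|_{C^1(B_3)} .
\]
Since $\int A_1:D^2(\zeta u)=-\int A_2:D^2(\zeta u)$, the result follows by duality.
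\end{proof}

We can now prove the main estimate of the paper.

\begin{prop}\label{prop:UI}
Let $\beta=1+1/(10s)$. Then $\|\overline e\|_\beta+\|\bS\|_\beta\le C$. Moreover,
\begin{equation}\label{eq:UI}
\lim_{M\to\infty}\limsup_{L\to\infty}\big\|(|\Sigma|-M)_+\big\|_1=0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: ellipticity.} For a unit vector $\nu$ and $z=r\hat z$,
\[
\nu\cdot D^2V(z)\nu=\frac{v'(r)}r+\Big(v''(r)-\frac{v'(r)}r\Big)(\hat z\cdot\nu)^2 .
\]
With $\gamma_i=1+\sum_{j:\,r_{ij}>r_*}r_{ij}^{-s-2}$, assumption \eqref{hyp:V} therefore gives
\[
\nu\cdot D_i\nu\le-c_0\ell_i^{-s-2}+C\gamma_i+C\sum_{j\ne i,\ r_{ij}\le r_*}r_{ij}^{-s-2}(\hat q_{ij}\cdot\nu)^2 .
\]
Suppose that $i$ is stable. Multiplying by $\ell_i^2\le1\wedge r_{ij}^2$, we get for every $\nu$
\begin{equation}\label{eq:cone}
\sum_{j\ne i,\ r_{ij}\le r_*}r_{ij}^{-s}(\hat q_{ij}\cdot\nu)^2\ge c\,\ell_i^{-s}-C\gamma_i .
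\end{equation}
By \eqref{eq:eta} and Lemma \ref{lem:pack}(i), we have $\sum_i\eta_i\gamma_i\le C\sum_i\eta_i\ell_i^{-3}$.

Let $\Sigma^{\rm rep}$ be the contribution to $\Sigma$ of the pairs with $r_{ij}\le r_*$, and put
\[
u=\sum_{i\text{ unstable}}\eta_i\ell_i^{-s}+\sum_i\eta_i\ell_i^{-3}\le2e .
\]
For interacting pairs, $\eta_{ij}$, $\eta_i$ and $\eta_j$ are comparable. So \eqref{eq:cone} and Lemma \ref{lem:pack}(i) show that, for a large constant $C_3$, the field $A=\Sigma^{\rm rep}+C_3u\,\mathrm{Id}$ satisfies
\begin{equation}\label{eq:A}
c\,e\,\mathrm{Id}\le A\le Ce\,\mathrm{Id},\qquad|\Sigma-A|\le Cu+\sum_i\eta_i|p_i|^2 .
\end{equation}

\emph{Step 2: $\|\Sigma-A\|_\beta\le C$.} By \eqref{eq:holder}, $\|\sum_i\eta_i\ell_i^{-3}\|_{3/2}\le C$ and $\|\sum_i\eta_i|g_i|^2\|_2\le C\|n\|_2\le C$. By \eqref{eq:w} and \eqref{eq:good},
\[
\Big\|\sum_i\eta_i|w_i|^2\Big\|_\beta^\beta\le CL^{-3}\la|w|^{2\beta}\ra\le CL^{-2}(L^3\log^2L)^{\beta-1}\le C .
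\]
The field $\sum_{\ell_i\le c_2r_0}\eta_i\ell_i^{-s}$ has $\|\cdot\|_1$ norm at most $CL^{-\delta}$ by Lemma \ref{lem:close}, and it is at most $CL^3$ on \eqref{eq:good}. Since $3(\beta-1)<\delta$, its $\|\cdot\|_\beta$ norm is bounded.

For dyadic $\ell\in[c_2r_0/2,1]$, let $e_\ell$ be the contribution to $e$ of the unstable particles with $\ell\le\ell_i\le2\ell$. For such $\ell$ we have $L^{-2}\le r_0^{s(1+\delta/2)}\le C\ell^{s+1/6}$. Lemma \ref{lem:unst} then gives $\|e_\ell\|_1\le C\ell^{1/6}$, while $e_\ell\le C\ell^{-s-3}$ by \eqref{eq:holder}. Hence
\[
\|e_\ell\|_\beta^\beta\le C\ell^{\,1/6-(s+3)/(10s)} .
\]
The exponent is positive, so $\sum_\ell\|e_\ell\|_\beta\le C$.

\emph{Step 3: higher integrability.} For each time and each realization, apply Lemma \ref{lem:ell}, rescaled to $\Lambda$, with
\[
E=\overline e,\qquad A_1=\overline A,\qquad A_2=\bS-\overline A-(\Pi+\cN)\,\mathrm{Id}.
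\]
Its hypotheses hold by \eqref{eq:darcy} and \eqref{eq:A}. Raise the conclusion to the power $\beta$ and average. Step 2 and Propositions \ref{prop:ent} and \ref{prop:darcy} give $\|\overline e\|_\beta\le C$, and then $\|\bS\|_\beta\le C$.

\emph{Step 4: removal of the time average.} Let $n^*(t,x)=\sup_{t\le t'\le t+1}n(t',x)$. Since $|\partial_tn|\le C\sum_i\eta_i|p_i|$, we have $\|n^*\|_1\le C$. If $n(q_i)>M$, then $n>cM$ on the unit ball centred at $q_i$. Therefore
\[
L^{-3}\Big\la\sum_{n(q_i)>M}r_i^{-s}\Big\ra\le C\|e\,\mathbf 1_{n>cM}\|_1\le C\|\overline e\,\mathbf 1_{n^*>cM}\|_1+CL^{-2}\le CM^{1/\beta-1}+CL^{-2}.
\]
Together with Lemma \ref{lem:dilute}, this gives for every $r<1$ and $M\ge1$
\[
\limsup_{L\to\infty}\Big\|\sum_{r_i\le r}\eta_ir_i^{-s}\Big\|_1\le CM^{1/\beta-1}+C_Mr^{1/2}.
\]
So the left-hand side tends to $0$ with $r$. Finally, by Lemma \ref{lem:pack}(i) and \eqref{eq:holder},
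\[
|\Sigma|\le C\sum_{r_i\le r}\eta_ir_i^{-s}+Cr^{-s-3}+\sum_i\eta_i|p_i|^2 .
\]
The last term is bounded in $\|\cdot\|_\beta$ by Step 2, and \eqref{eq:UI} follows.
\end{proof}

\section{Local equilibrium}\label{sec:loc}

Let $\mu_L$ be the law of the periodically extended configuration $\omega=\sum_i\delta_{q_i(t)-z}$, where $t\in[0,TL^2]$ and $z\in\Lambda$ are uniformly distributed. By Lemma \ref{lem:pack}(ii),
\begin{equation}\label{eq:muen}
\EE_{\mu_L}\sum_{x\in\omega\cap Q_1}\Big(1+\sum_{y\in\omega\setminus x}|x-y|^{-s}\Big)\le C .
\end{equation}
In particular, the number of points in a bounded set has bounded second moment, and $(\mu_L)$ is tight for the vague topology. It suffices to prove Theorem \ref{thm:main} along a sequence on which $\mu_L$ converges to some $\mu$, and we fix such a sequence. The law $\mu$ is translation invariant. By lower semicontinuity it has no multiple points and satisfies \eqref{eq:muen}.

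For an open cube $Q$ and $q\in Q^k$, put $U(q|\omega)=U(q)+\sum_{i\le k}\sum_{y\in\omega\setminus\overline Q}V(q_i-y)$.

\begin{lemma}\label{lem:gibbs}
Under $\mu$, given the configuration outside $\overline Q$ and given $\omega(Q)=k$, the points in $Q$, listed in random order, have a density proportional to $\exp(-U(q|\omega))$.
\end{lemma}

\begin{proof}
Let $O\subset Q^k$ be the open connected set of $k$-tuples of distinct points, and let $\zeta\in C_c^\infty(O;\R^{3k})$. Let $\theta:\R^3\to[0,1]$ be smooth, equal to $0$ on $\overline Q$ and to $1$ outside a compact set. Define
\[
\xi_i=\int_\Lambda\ \sum_{i_1,\dots,i_k\text{ distinct}}\ \sum_{a=1}^k\mathbf 1_{i=i_a}\,\zeta_a(q_{i_1}-z,\dots,q_{i_k}-z)\prod_{j\notin\{i_1,\dots,i_k\}}\theta(q_j-z)\d z .
\]
A term and its first derivatives vanish unless $i_1,\dots,i_k$ are exactly the particles in $z+\overline Q$. Hence $|\xi_i|\le C$, $|\na_j\xi_i|\le C\mathbf 1_{r_{ij}\le C}$ and $\|D\xi\|_{\rm op}^2\le|D\xi|^2\le C\cE$. By \eqref{eq:test2}, $L^{-3}\la F\cdot\xi+\dv\xi\ra=O(L^{-1/2})$.

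The left-hand side is the $\mu_L$-expectation of a continuous local function, bounded by a constant times the number of points in a fixed ball. In the limit,
\[
\EE_\mu\Big[\mathbf 1_{\omega(Q)=k}\big(\dv\zeta-\zeta\cdot\na U(\cdot|\omega)\big)(q)\prod_{y\in\omega\setminus\overline Q}\theta(y)\Big]=0,
\]
where $q$ lists the points in $Q$ in random order. The products form a multiplicative class that generates the exterior $\sigma$-field, and the constant $1$ is a bounded pointwise limit of them. The identity therefore holds conditionally on the exterior configuration, simultaneously for a countable dense set of $\zeta$. It says that $\exp(U(\cdot|\omega))$ times the conditional law of $q$ has zero gradient in the sense of distributions on $O$.
\end{proof}

We define the block density and the block stress by
\[
\rho_b=\frac{\omega(Q_b)}{b^3},\qquad
\sigma_b=\rho_b\,\mathrm{Id}-\frac1{2b^3}\sum_{x\in\omega\cap Q_b}\ \sum_{y\in\omega\setminus x}\na V(x-y)\otimes(x-y).
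\]
By \eqref{eq:muen} and the mean ergodic theorem, they converge in $L^1(\mu)$ as $b\to\infty$ to translation invariant random variables $\rho_\infty$ and $\sigma_\infty$. The following form of the virial theorem does not need uniqueness of the Gibbs state.

\begin{lemma}\label{lem:virial}
We have $\sigma_\infty=P(\rho_\infty)\,\mathrm{Id}$, $\mu$-almost surely.
\end{lemma}

\begin{proof}
On $\{\rho_\infty=0\}$ the configuration is almost surely empty, so we may consider $\rho_\infty>0$. Let $A$ be a matrix close to $\mathrm{Id}$, and put $J=\det A$. Let $k=\omega(Q_b)$ and let $q$ list the points in $Q_b$. Points in $Q_{b-2R_0}$ do not interact with the exterior of $Q_b$. Hence $\frac1{k!}\int_{Q_b^k}\exp(-U(q|\omega))\d q\ge Z(Q_{b-2R_0},k)$. Lemma \ref{lem:gibbs} and a change of variables give
\[
\EE_\mu\Big[\exp\big(U(q|\omega)-U(Aq)\big)\,\frac{J^kZ(Q_{b-2R_0},k)}{Z(AQ_b,k)}\Big]\le1 .
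\]

By the ergodic theorem, $b^{-3}U(Aq)$ converges in $L^1(\mu)$ to
\[
u(A)=\EE_\mu\Big[\frac12\sum_{x\in\omega\cap Q_1}\sum_{y\in\omega\setminus x}V(A(x-y))\ \Big|\ \mathcal I\Big],
\]
where $\mathcal I$ is the invariant $\sigma$-field. Here we used that pairs crossing $\partial Q_b$ contribute $O(b^2)$ in $L^1(\mu)$. For the same reason $b^{-3}U(q|\omega)\to u(\mathrm{Id})$. Markov's inequality and \eqref{eq:thermo} now imply that, almost surely,
\[
u(\mathrm{Id})-u(A)+\rho_\infty\log J-\cF(\rho_\infty)+J\cF(\rho_\infty/J)\le0 .
\]
Take $A=\mathrm{Id}+\tau B$, with $\tau$ and the entries of $B$ rational. By \eqref{hyp:V} and \eqref{eq:muen}, the left-hand side equals $\tau(\sigma_\infty-P(\rho_\infty)\mathrm{Id}):B+o(\tau)$. Since $\tau$ can have either sign, the lemma follows.
\end{proof}

\begin{prop}\label{prop:one}
As $L\to\infty$ and then $b\to\infty$, we have $\Sigma*\kappa_b-P(n*\kappa_b)\,\mathrm{Id}\to0$ in measure.
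\end{prop}

\begin{proof}
Regard $\rho_b$ and $\sigma_b$ as fields, by evaluating them on the configuration seen from $x$. As $b\to\infty$, the functions $\eta_i*\kappa_b$, and $\eta_{ij}*\kappa_b$ for interacting pairs, differ from $\kappa_b(\cdot-q_i)$ by $o(1)$ in $L^1(\Lambda)$, uniformly. Moreover,
\[
\Big\|\sum_i\kappa_b(x-q_i)(p_i\otimes p_i-\mathrm{Id})\Big\|_1\le Cb^{-3/2}+CL^{-3}\la|g||w|+|w|^2\ra\le C(b^{-3/2}+L^{-1}).
\]
So $\|n*\kappa_b-\rho_b\|_1+\|\Sigma*\kappa_b-\sigma_b\|_1\to0$ in the iterated limit. For fixed $b$, the function $1\wedge|\sigma_b-P(\rho_b)\mathrm{Id}|$ is bounded and $\mu$-almost everywhere continuous. Its $\mu_L$-expectation thus converges to its $\mu$-expectation, which tends to $0$ as $b\to\infty$ by Lemma \ref{lem:virial}. We conclude by the continuity of $P$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first pass from microscopic to macroscopic blocks. The density may oscillate between coexisting phases, but the pressure cannot.

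\begin{prop}\label{prop:two}
\begin{itemize}
\item[\emph{(i)}] As $L\to\infty$ and then $b\to\infty$, $\|\Sigma*\kappa_b-\Pi\,\mathrm{Id}\|_1\to0$.
\item[\emph{(ii)}] As $L\to\infty$ and then $\lambda\to0$, $P(n*\kappa_{\lambda L})-\Pi\to0$ in measure.
\end{itemize}
\end{prop}

\begin{proof}
By Jensen's inequality, \eqref{eq:UI} holds for $\Sigma*\kappa_b$ uniformly in $b$. Let $\Sigma^\circ$ be the trace-free part of $\Sigma$. Proposition \ref{prop:one} gives $\|\Sigma^\circ*\kappa_b\|_1\to0$. The same holds for $\overline{\Sigma^\circ}*\kappa_b$, since a time shift of length at most one changes these norms by $O(L^{-2})$. Interpolating with Proposition \ref{prop:UI}, we get $\|\overline{\Sigma^\circ}*\kappa_b\|_{\beta_1}\to0$ for $1<\beta_1<\beta$. By \eqref{eq:darcy},
\[
\tfrac13\tr\bS*\kappa_b=\Pi*\kappa_b+\cN*\kappa_b-\Delta^{-1}\dv\dv\big(\overline{\Sigma^\circ}*\kappa_b\big).
\]
The Calder\'on-Zygmund inequality and Proposition \ref{prop:darcy} yield $\|\bS*\kappa_b-\Pi\,\mathrm{Id}\|_1\to0$.

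By \eqref{eq:balance}, we have for $0\le\tau\le1$
\begin{equation}\label{eq:slow}
\|n*\kappa_b(\cdot+\tau,\cdot)-n*\kappa_b\|_1\le C/b .
\end{equation}
Proposition \ref{prop:one} and the continuity of $P$ then show that $\Sigma*\kappa_b(\cdot+\tau,\cdot)-\Sigma*\kappa_b\to0$ in measure, uniformly in $\tau$. By \eqref{eq:UI} this convergence also holds in $\|\cdot\|_1$. Averaging over $\tau$ proves (i).

In particular $P(n*\kappa_b)-\Pi\to0$ in measure. Fix $a\ge0$ and put $\Upsilon_a=\tanh(\Pi-P(a))$. Since $P$ is nondecreasing and $\|n\|_2\le C$, the negative part of $(n*\kappa_b-a)\Upsilon_a$ tends to $0$ in $\|\cdot\|_1$. Convolve with $\kappa_{\lambda L}$. By Proposition \ref{prop:darcy}, taking $\Upsilon_a$ out of the convolution costs at most $C_a\varpi(\lambda)^{1/2}$. Removing $\kappa_b$ then costs $o(1)$ as $L\to\infty$. With $u=n*\kappa_{\lambda L}$ we obtain
\begin{equation}\label{eq:minty}
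\lim_{\lambda\to0}\limsup_{L\to\infty}\big\|\big((u-a)\Upsilon_a\big)_-\big\|_1=0 .
\end{equation}

Given $M,\alpha>0$, choose $\theta\in(0,1)$ such that $P$ varies by less than $\alpha$ on subintervals of $[0,M+2]$ of length $2\theta$. Suppose that $u\le M$, $\Pi\ge-\alpha$ and $|\Pi-P(u)|>2\alpha$. If $\Pi>P(u)$, choose $a\in\theta\Z\cap[u+\theta,u+2\theta]$. Otherwise $P(u)>\alpha$, so $u>2\theta$, and we choose $a\in\theta\Z\cap[u-2\theta,u-\theta]$. In both cases $(u-a)\Upsilon_a\le-\theta\tanh\alpha$. Only finitely many values of $a$ occur, so this event has vanishing measure by \eqref{eq:minty}. The set $\{\Pi<-\alpha\}$ has vanishing measure because $P\ge0$, and $\{u>M\}$ has measure at most $C/M$. This proves (ii).
\end{proof}

\subsection{The Langevin case}\label{sec:langevin}

Let $\varphi\in C^\infty(\T^3)$. We test \eqref{eq:balance} with the part of $\varphi(\eps x+\eps p)$ that is affine in $p$, and set
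\[
\Psi=\eps^3\int_\Lambda\big(n\,\varphi(\eps x)+\eps\,m\cdot\na\varphi(\eps x)\big)\d x .
\]
The transport and friction terms cancel, which leaves
\begin{equation}\label{eq:Psi}
\d\Psi=\eps^2\Big(\eps^3\int_\Lambda\Sigma:D^2\varphi(\eps x)\d x\Big)\d t+\d\mathcal M .
\end{equation}
The martingale $\mathcal M$ has quadratic variation at most $C\eps^8NTL^2=O(\eps^3)$ on $[0,TL^2]$.

The term of $\Psi$ containing $m$ is bounded by $C\eps L^{-3/2}|p|$. By \eqref{eq:energy} and the exponential martingale inequality, $H$ increases by more than $3N+L^3$ during a given unit time interval with probability at most $\exp(-L^3)$. Using \eqref{eq:good} at integer times, we get $\sup_{t\le TL^2}|p|^2\le CL^3$ with probability tending to one. So this term tends to $0$ uniformly in time, in probability.

Let $n_\eps(t,x)=n(t/\eps^2,x/\eps)$. This is a mollification of $\rho_\eps$ at scale $\eps$, so the two have the same limits. The bracket in \eqref{eq:Psi} has bounded second moment at each time. It follows that $(n_\eps)$ is tight in the space of weakly continuous measure-valued paths. Let $\rho$ be a limit in law. By \eqref{eq:holder} and \eqref{eq:good}, almost surely $\|\rho(t)\|_{L^{1+s/3}}\le C$ for rational $t$, and hence for all $t$.

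In \eqref{eq:Psi} we may replace $\Sigma$ by $\Sigma*\kappa_b$, with an error $O(\eps b)$, and then by $\Pi\,\mathrm{Id}$, by Proposition \ref{prop:two}(i). Let $P_M=P\wedge M$. Propositions \ref{prop:darcy} and \ref{prop:two}(ii) give
\begin{gather*}
\limsup_{\lambda\to0}\limsup_{L\to\infty}\|\Pi-P_M(n*\kappa_{\lambda L})\|_1\le CM^{-3/s},\\
\limsup_{\lambda\to0}\limsup_{L\to\infty}\|P_M(n*\kappa_{\lambda L})\|_{1+3/s}\le C,
\end{gather*}
with $C$ independent of $M$. For fixed $M$ and $\lambda$, the map $\rho\mapsto P_M(\rho*\kappa_\lambda)$ is bounded and continuous from the path space to $L^2((0,T)\times\T^3)$. We let $L\to\infty$, then $\lambda\to0$, then $M\to\infty$. This gives $\EE\iint P(\rho)^{1+3/s}\d x\d t\le C$, and shows that \eqref{eq:weak} holds almost surely for each $t$ and $\varphi$. By continuity and separability, $\rho$ is almost surely a weak solution.

It remains to prove uniqueness. Let $\rho_1,\rho_2$ be weak solutions with the same initial datum, and let $\iota$ be a smooth mollifier. By \eqref{eq:weak},
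\[
\frac12\|(\rho_1-\rho_2)(t)*\iota\|_{\dot H^{-1}}^2=-\int_0^t\!\!\int\big((\rho_1-\rho_2)*\iota\big)\big((P(\rho_1)-P(\rho_2))*\iota\big)\d x\d t' .
\]
The exponents $1+s/3$ and $1+3/s$ are conjugate. So, as $\iota$ tends to the Dirac mass, the right-hand side tends to $-\iint(\rho_1-\rho_2)(P(\rho_1)-P(\rho_2))\le0$. Hence $\rho_1=\rho_2$. The limit is deterministic and does not depend on the subsequence, which proves Theorem \ref{thm:main} for \eqref{eq:lang}.

\subsection{The overdamped case}\label{sec:overdamped}

For \eqref{eq:over}, both $U$ and $\na U$ belong to $L^2(G)$. The collision set $\{U=\infty\}$ therefore has zero capacity, and the process started from $h_0G$ never reaches it. It is reversible with respect to $G$. We again assume \eqref{hyp:bdd}. With $u=\na\log h_t(q(t))$, the entropy inequality reads
\begin{equation}\label{eq:fisher}
\int_0^\infty\EE|u|^2\d t\le CL^3 .
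\end{equation}
Introduce an independent standard Gaussian vector $p=g$, and put $w=0$. In the definition of $\Sigma$, replace $p_i\otimes p_i$ by $\mathrm{Id}$. Proposition \ref{prop:ent} then holds as before. The dynamics entered the rest of the proof in three places, which we now check.

\emph{Proposition \ref{prop:test}.} Integration by parts gives
\[
\la F\cdot\xi+p\cdot D\xi\,p\ra=\la F\cdot\xi+\dv\xi\ra=-\la u\cdot\xi\ra .
\]
There is no boundary term, because $h_t$ is bounded and $\exp(-U)$ vanishes faster than any power at collisions. By \eqref{eq:fisher}, both \eqref{eq:test1} and \eqref{eq:test2} follow. Hence Lemmas \ref{lem:unst}--\ref{lem:dilute} and Section \ref{sec:loc} apply.

\emph{The evolution of $n$.} It\^o's formula gives
\[
\d n=\dv\dv\Sigma\d t-\sqrt2\sum_i\na\eta(x-q_i)\cdot\d B_i .
\]
By \eqref{eq:eta}, $\|\dv\Sigma\|_1+\|\dv\dv\Sigma\|_1\le C$. With Doob's inequality, this gives the bound $\|n^*\|_1\le C$ used in Proposition \ref{prop:UI}. Since $\|\na\eta*\kappa_b\|_{L^2}\le Cb^{-3/2}$, it also gives \eqref{eq:slow}. Equation \eqref{eq:Psi} holds with $\Psi=\eps^3\int_\Lambda n\,\varphi(\eps x)\d x$, so no corrector has to be estimated.

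\emph{Proposition \ref{prop:darcy}.} We use the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}. Fix $x$ and let $\Phi(q)=\Gamma*n(x)$. Then $\na_i\Phi=-K(x-q_i)$, and the generator $\mathcal L$ of \eqref{eq:over} satisfies $\mathcal L\Phi=\Delta^{-1}\dv\dv\Sigma$. The law of the process has density $h_0(q(0))$ with respect to the stationary law. The conditional expectation of this density, given the path after time $t$, is $h_t(q(t))$. By reversibility and Girsanov's theorem, the time-reversed process has drift $F+2u$. Adding the forward and backward It\^o formulas for $\Phi$ on $[t,t+1]$, we obtain
\[
\Delta^{-1}\dv\dv\bS=\overline{K[u]}+\cN .
\]
Here $-2\cN$ is the sum of a forward and a backward martingale increment, each with quadratic variation $2\sum_i\int_t^{t+1}|K(x-q_i)|^2\d t'$. Define $\Pi$ as $\overline{K[u]}$ plus the spatial mean of $\frac13\tr\bS$. The estimates of Proposition \ref{prop:darcy} follow, with \eqref{eq:fisher} in place of \eqref{eq:w}.

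With these three substitutions, Propositions \ref{prop:UI} and \ref{prop:two} and the argument of Section \ref{sec:langevin} apply to \eqref{eq:over}. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
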